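\documentclass[12pt,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}
\newcommand{\sym}{\operatorname{Sym}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\kl}{\operatorname{kl}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\J}{\mathcal J}
\newcommand{\fl}{\mathfrak l}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\mathop{}\!\mathrm d}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
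\numberwithin{equation}{section}

\title[Symmetric cube $L$-functions in short windows]{The first moment of symmetric cube $L$-functions in windows of square root length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We evaluate, with a power saving, the first moment of $L(1/2,\sym^3\phi)$ over Hecke--Maass forms in every spectral window of length $T^{1/2+\delta}$ at height $T$, and in almost every window of length $T^{1/3+\delta}$. Huang and S\"odergren required length $T^{3/4+\delta}$. We also prove the Lindel\"of bound on average for symmetric cube central values of spherical forms over $\Q(\sqrt{-3})$.

The proof rests on an exact reciprocity formula. Over $\Q$ its dual side consists of forms with nebentypus $\chi_{-3}$, whose central values have no positivity. We control them by base change to $\Q(\sqrt{-3})$, where the central values on both sides of the formula are nonnegative and the formula can be iterated.
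\end{abstract}
\maketitle

\section{Introduction}

The smaller a family of $L$-functions is, the more its moments say about its members. For Maass forms with spectral parameter near $T$, one therefore asks how short the spectral window may be. Lindel\"of bounds on average are known in windows of length $T^{1/3}$ for the fourth moment of Hecke $L$-functions, by Jutila \cite{Ju}, and of length $T^{1/5+\eps}$ for the second moment of symmetric square $L$-functions, by Khan--Young \cite{KY}.

For the symmetric cube, which is automorphic by Kim--Shahidi \cite{KS}, the subject is recent. Hoffstein--Jung--Lee \cite{HJL} found infinitely many nonzero central values over $\Q(\sqrt{-3})$, and Huang--Li \cite{HL} bounded the tenth moment over $\Q$. Huang--S\"odergren \cite{HS} then evaluated the first moment in windows of length at least $T^{3/4+\delta}$. In this paper we lower the exponent $3/4$ to $1/2$ for all windows, and to $1/3$ for almost all windows.

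\subsection{Main results}

Let $\mathcal B$ be an orthonormal basis of Hecke--Maass cusp forms for $\mathrm{SL}_2(\Z)$, of both parities, with spectral parameters $t_\phi>0$. For an even Schwartz function $h$, put
\[
 \cL_\phi=\frac{L(1/2,\sym^3\phi)}{L(1,\sym^2\phi)},\qquad
 E_h(T,M)=\sum_{\phi\in\mathcal B}\cL_\phi\,h\!\left(\frac{t_\phi-T}M\right)-\frac13TM\int_\R h(x)\dd x .
\]
Suppose that $h$ is also real on $\R$, entire, and rapidly decreasing in horizontal strips. Then \cite[Theorem~1.1]{HS} states that, for $0<\delta<1/8$,
\begin{equation}\label{eq:HS}
 E_h(T,M)\ll T^{5/2+\eps}/M\qquad(T^{3/4+\delta}\le M\le T^{1-\delta}).
\end{equation}

\begin{theorem}\label{thm:main}
Let $\delta>0$ and let $h$ be an even Schwartz function. Uniformly for $T^\delta\le M\le T^{1-\delta}$,
\[
 E_h(T,M)\ll_{h,\delta,\eps}T^\eps\left(\frac{T^2}M+MT^{1/2}\right).
\]
This saves a power of $T$ over the main term for $M\ge T^{1/2+\delta}$.
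\end{theorem}

\begin{theorem}\label{thm:mean}
With the same $h$ and $\delta$, uniformly for $X^\delta\le M\le X^{1-\delta}$,
\[
 \frac1X\int_X^{2X}|E_h(T,M)|^2\dd T\ll_{h,\delta,\eps}X^\eps\left(\frac{X^3}M+M^2X\right).
\]
In particular, if $M\ge X^{1/3+\delta}$, then $E_h(T,M)\ll T^{1-\delta/2}M$ for all $T\in[X,2X]$ outside a set of measure $O(X^{1-\delta})$.
\end{theorem}

\begin{remark}
Theorem~\ref{thm:main} improves \eqref{eq:HS} by a power of $T$ in the whole range of \eqref{eq:HS}. We use \eqref{eq:HS} once, at $M=T^{1-\eps}$, to supply the main term. This is the source of the term $MT^{1/2}$, which we have not tried to reduce.
\end{remark}

\subsection{Applications}

The numbers $\cL_\phi$ are nonnegative by Lapid--Rallis \cite{LR}, so the smoothing can be removed.

\begin{corollary}[Sharp cutoff]\label{cor:sharp}
For $T\ge2$,
\[
 \sum_{t_\phi\le T}\frac{L(1/2,\sym^3\phi)}{L(1,\sym^2\phi)}=\frac{T^2}6+O_\eps(T^{3/2+\eps}).
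\]
\end{corollary}

The three applications given in \cite{HS} extend to the new range.

\begin{corollary}[Non-vanishing, large values and cubic periods]\label{cor:app}
Let $T^{1/2+\delta}\le M\le T^{1-\delta}$, and consider the forms with $T\le t_\phi\le T+M$. Of these, $\gg M^{10/9}T^{-\eps}$ have $L(1/2,\sym^3\phi)\neq0$, and $O(T^{1+\eps}M/Y)$ have $L(1/2,\sym^3\phi)>Y$. The sum of $|\langle1,\phi^3\rangle|$ over them is $O(MT^\eps)$.
\end{corollary}

\subsection{An analogue over the Eisenstein field}

Let $K=\Q(\sqrt{-3})$. A cuspidal representation $\Pi$ of $\mathrm{PGL}_2$ over $K$ has $\Pi_\infty=\chi\boxplus\chi^{-1}$, where
\begin{equation}\label{eq:chi}
 \chi(z)=|z|^{2it}(z/|z|)^k,\qquad k\in\Z .
\end{equation}
The spherical forms are those with $k=0$.

\begin{theorem}\label{thm:K}
Fix $a\ge0$. For $1\le W\le U$,
\[
 \sum_{\substack{|t|,|k|\le U\\ \min(|t|,|k|)\le W}}L(\tfrac12,\sym^3\Pi)\ll_{a,\eps}U^{3+\eps}W,
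\]
where $\Pi$ runs over such representations of conductor dividing $(\sqrt{-3})^a$.
\end{theorem}

This is the bound predicted by the Lindel\"of hypothesis. By base change it gives the input needed for Theorems~\ref{thm:main} and~\ref{thm:mean}.

\begin{corollary}\label{cor:second}
Fix $a\ge1$. Let $\pi$ run over the cuspidal representations of $\GL_2$ over $\Q$ with central character $\chi_{-3}$, conductor dividing $3^a$, and spectral parameter or weight at most $V$. Then, for $V\ge1$,
\[
 \sum_\pi|L(\tfrac12,\sym^3\pi)|^2\ll_{a,\eps}V^{3+\eps}.
\]
\end{corollary}

\begin{remark}
One expects an asymptotic formula in every window of length $T^\delta$, and we do not prove this. The Lindel\"of hypothesis would give $V^{2+\eps}$ in Corollary~\ref{cor:second}. With that input our method would reach $T^{1/3+\delta}$ for all windows and $T^\delta$ for almost all. Convexity gives $V^{4+\eps}$, which would reach only $T^{3/5+\delta}$ for all windows.
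\end{remark}

\subsection{Sketch of the proof of Theorem~\ref{thm:main}}

The Kuznetsov formula leads to sums of $S(1,n^3;c)$ with $n\le T^2$ and $c\le T^2/M$. Huang and S\"odergren apply Poisson summation in $n$, move a cubic phase $\e(-m^3/27c)$ from the analytic weight into the arithmetic sum, and apply Poisson summation again. We take this step from them, together with their Hecke expansion of the symmetric cube. They bound the resulting complete sums. We evaluate them: away from $3$ they are again Kloosterman sums with a cubic argument, multiplied by $\chi_{-3}(c)$. This evaluation is related to an identity of Duke--Iwaniec \cite{DI}, which Herman \cite{He} used in connection with the symmetric cube. We prove it directly.

The Kuznetsov formula can now be applied backwards. With $V=T/M$, the oscillating part of the moment has the rough shape
\[
 \frac M{\sqrt V}\sum_{|t_\pi|\ll V}L(\tfrac12,\sym^3\pi)\times(\text{a phase}),
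\]
where $\pi$ has central character $\chi_{-3}$. There are about $V^2$ terms. Cauchy's inequality and Corollary~\ref{cor:second} give $MV^2=T^2/M$.

The number $|L(1/2,\sym^3\pi)|^2$ is the symmetric cube central value of the base change of $\pi$ to $K$, whose parameters satisfy $tk=0$. The full family over $K$ has size $V^4$, so we must isolate a neighbourhood of the two axes. Over $K$ the character $\chi_{-3}$ becomes trivial, and we show that reciprocity carries such neighbourhoods to smaller ones. By positivity, a bound $U^{3+\beta}W$ in Theorem~\ref{thm:K} then improves itself to $U^{3+\beta/2}W$.

The model for our reciprocity formula is that of Kuznetsov and Motohashi \cite{Mo} for the fourth moment of Hecke $L$-functions. Formulas of this kind have been combined with positivity by Humphries--Khan \cite{HK}, following Jutila, and in the bootstrap argument of Adve et al.\ \cite{Boot}.

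\subsection*{Organization and notation}

Section~\ref{sec:prelim} recalls standard material, and Section~\ref{sec:rec} proves the reciprocity formula over both fields. Section~\ref{sec:proof} deduces Theorems~\ref{thm:main} and~\ref{thm:mean} from it and from Corollary~\ref{cor:second}. Section~\ref{sec:app} treats the applications. Section~\ref{sec:K}, which is independent of Sections~\ref{sec:proof} and~\ref{sec:app}, proves Theorem~\ref{thm:K} and Corollary~\ref{cor:second}.

We put $\e(x)=e^{2\pi ix}$. The exponent $\eps$ is arbitrarily small, and $A,N$ are arbitrarily large. A quantity is negligible if it is $O_A(T^{-A})$. We fix a smooth real radial function $\Psi$ on $\C$, equal to $1$ for $|v|\le1/4$ and to $0$ for $|v|\ge1/2$. An operator \emph{costs} $C$ on a class of functions if it maps the class into $C$ times the class, with new implied constants.

\section{Preliminaries}\label{sec:prelim}

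In Sections~\ref{sec:prelim} and~\ref{sec:rec}, $F$ is $\Q$ or $K$. Let $\fl$ be its prime above $3$, and let $S=\{\infty,\fl\}$. Let $\omega$ be the Hecke character of $F(\sqrt{-3})/F$, so that $\omega=1$ when $F=K$. Let $\psi$ be the standard character of $\mathbb A_F/F$, with $\psi_\infty(x)=\e(\operatorname{Tr}x)$. At each place $p$ we use the self-dual measure, the normalized absolute value, and
\[
 \dd^\times x=\dd x/|x|_p,\qquad \widehat g(\mu)=\int g(x)\psi(\mu x)\dd x .
\]
On $\C$ we keep $|z|$ for the usual modulus, so $|z|_\infty=|z|^2$. At a finite place, $q$ is the norm and $\varpi$ is a uniformizer.

\subsection{The spectrum and the central values}

Let $\eta\in\{1,\omega\}$. Let $\cF_\eta$ consist of the cuspidal representations and the unitary Eisenstein representations $\chi_1\boxplus\chi_2$ of $\GL_2$ over $F$ that have central character $\eta$ and are unramified outside $S$. Write $\cF_\eta(a)$ for those with conductor exponent at most $a$ at $\fl$. The spectral measure $\dd\pi$ gives mass $1/L^S(1,\Ad\pi)$ to a cuspidal $\pi$. On each Eisenstein line it is a positive constant times $|L^S(1,\chi_1/\chi_2)|^{-2}\dd t$.

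Over $K$ put $\nu=it+k/2$, with $t,k$ as in \eqref{eq:chi}. Over $\Q$ put $\nu=it$ for a principal series with spectral parameter $t$, and $\nu=k/2$ for the discrete series of weight $k+1$. The Ramanujan conjecture is known with exponent $7/64$ at all places \cite{BB}. We fix $\theta$ with $7/64<\theta<1/9$.

On $\cF_\eta(a)$ we have $L^S(1,\Ad\pi)^{\pm1}\ll(1+|\nu|)^\eps$ for cuspidal $\pi$ \cite{HLock,Li}, and the Eisenstein density is $O((1+|\nu|)^\eps)$. Weyl's law therefore gives, for $U\ge1$,
\begin{equation}\label{eq:weyl}
 \int_{|\nu|\le U}\dd\pi\ll U^{4+\eps}\quad(F=K),\qquad
 \int_{U-1\le|\nu|\le U}\dd\pi\ll U^{1+\eps}\quad(F=\Q).
\end{equation}

\begin{lemma}\label{lem:L}
Let $\pi\in\cF_\eta(a)$.
\begin{enumerate}
\item If $\pi$ is cuspidal, then $L^S(s,\sym^3\pi)$ is holomorphic for $s\ne1$. It is polynomially bounded in $\nu$, locally uniformly there.
\item We have $L^S(1/2,\sym^3\pi)\ll(1+|\nu|)^{10/3}$. If $F=\Q$ and $\pi$ is Eisenstein or dihedral, the exponent may be taken to be $1+\eps$.
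\item If $\eta=1$, then $L^S(1/2,\sym^3\pi)\ge0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \cite{KS}, $\sym^3\pi$ is an isobaric sum of unitary cuspidal representations. For cuspidal $\pi$, a summand of degree one occurs only in the dihedral case, and has finite order because $\eta$ does. This gives (1).

The analytic conductor is $C\ll(1+|\nu|)^{4[F:\Q]}$, and the Euler product converges absolutely for $\Re s>1+21/64$. Convexity gives $C^{1/4+21/128+\eps}$ in general, and $C^{1/4+\eps}$ when $\pi$ is tempered. This gives (2).

Lapid--Rallis \cite[Theorem~1]{LR} prove that a symplectic cuspidal representation has nonnegative central value. Let $\eta=1$. If $\sym^3\pi$ is cuspidal, it is symplectic. If $\pi$ is Eisenstein or tetrahedral, then $\sym^3\pi$ has the form $\sigma\boxplus\widetilde\sigma$ with $\sigma$ unitary. If $\pi$ is dihedral, then $\sym^3\pi$ is a sum of two representations of $\mathrm{PGL}_2$, each of one of these two kinds. Finally, the local factors at $S$ are positive at $1/2$, since $3\theta<1/2$.
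\end{proof}

\subsection{Bessel functions}

Let $\pi$ be a generic unitary representation of $\GL_2(F_p)$ with central character $\eta_p$. Its Bessel function $\J_\pi(\xi)$ is $|\xi|_p^{-1/2}$ times the kernel of the Weyl element in the Kirillov model. We suppress a sign $\eta_p(-1)$, which does not depend on $\pi$. The local functional equation says that the Mellin transform of $\J_\pi$ at $\chi|\cdot|_p^u$ is $\gamma(1-u,\widetilde\pi\otimes\chi^{-1},\psi)$. Put
\[
 B_\pi(\Phi)=\int_{F_p^\times}\Phi(\xi)\J_\pi(\xi)\dd^\times\xi .
\]

Now let $p=\infty$; see \cite{CPS,Qi} for the following formulas. For a principal series,
\begin{equation}\label{eq:J}
 \J_{\chi_1\boxplus\chi_2}(\xi)=\int\chi_1(x)\chi_2(\xi/x)\psi(x+\xi/x)\dd^\times x,
\end{equation}
as an oscillatory integral. For the discrete series of weight $k+1$, $\J_\pi(\xi)$ is $2\pi J_k(4\pi\sqrt\xi)\one_{\xi>0}$ times a power of $i$. In all cases
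\begin{equation}\label{eq:ode}
 \bigl((\xi\partial_\xi)^2+4\pi^2\xi\bigr)\J_\pi=\nu^2\J_\pi,\qquad
 \J_\pi(\xi)\ll(1+|\nu|)(1+|\xi|_\infty^{-\theta}).
\end{equation}
For the bound, estimate \eqref{eq:J} trivially where $|x|+|\xi/x|\ll(1+|\nu|)(1+|\xi|^{1/2})$, and integrate by parts elsewhere. Over $\C$ the same differential equation holds in $\bar\xi$, with eigenvalue $(it-k/2)^2$. By \eqref{eq:ode},
\begin{equation}\label{eq:decay}
 B_\pi(\Phi)\ll_N(1+|\nu|)^{-N}
\end{equation}
whenever $\Phi$ and all its Euler derivatives are $O_A(|\xi|_\infty^{1/9}(1+|\xi|)^{-A})$.

For a Schwartz function $g$ on $F_\infty$ and $\Re s>1/3$, define
\[
 \Lambda_\pi(g;s)=\int g(y)|y|_\infty^s\J_\pi(y^3)\dd^\times y .
\]
This is holomorphic in $s$ and rapidly decreasing in $\nu$. Moreover,
\begin{equation}\label{eq:casimir}
 \nu^2\Lambda_\pi(g;s)=\Lambda_\pi(\Omega_sg;s),\qquad
 \Omega_s=\tfrac19(y\partial+s)^2+4\pi^2y^3,
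\end{equation}
where $\partial=\partial/\partial y$. Over $\C$, the operator $\overline\Omega_s$ formed with $\bar y$ and $\bar\partial$ gives the eigenvalue $(it-k/2)^2$.

We also need non-unitary principal series $\sigma$ with bounded $\nu$, and with $k=0$ over $\C$. For these, $\J_\sigma(\xi)\ll1$ when $|\xi|\ge1$. If $2\nu\notin\Z$, the Bessel series gives
\begin{equation}\label{eq:series}
 \J_\sigma(\xi)=|\xi|_\infty^{\nu}A_+(\xi)+|\xi|_\infty^{-\nu}A_-(\xi)
\end{equation}
on each component of $F_\infty^\times$, with $A_\pm$ smooth up to $0$ and meromorphic in $\nu$. Hence $\Lambda_\sigma(\,\cdot\,;s)$ continues meromorphically in $(s,\nu)$ as a tempered distribution, and \eqref{eq:casimir} persists.

Finally, we can prescribe a spectral weight as follows. Let $\Gamma\in C_c^\infty(F_\infty)$ be supported in $|w|\le1/2$. Put $G(v)=\Gamma(2\cosh v-2)$ for $|v|\le1$, and
\begin{equation}\label{eq:PhiGamma}
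 \Phi(z^2)=|z|_\infty\sum_\pm\psi(\pm2z)\widehat\Gamma(\pm z),
\end{equation}
with $\Phi=0$ on non-squares. Substitute $x=z\tau$ in \eqref{eq:J} and use Fourier inversion in $z$. For $\pi=\chi\boxplus\chi^{-1}$ this gives, with an absolute constant $c>0$,
\begin{equation}\label{eq:inversion}
 B_\pi(\Phi)=c\,\check G(\pi),\qquad \check G(\pi)=\int_{|v|\le1}G(v)\chi(e^{2v})\dd v .
\end{equation}

\subsection{The Kuznetsov formula}

Let $f$ be a smooth function on $\GL_2(F_p)$, compactly supported modulo the centre and transforming under the centre by $\eta_p$. Put
\[
 \Phi_f(\xi)=|\xi|_p^{-1/2}\iint f\begin{pmatrix}x&xy-\xi\\1&y\end{pmatrix}\psi(x+y)\dd x\dd y,\qquad
 B_\pi(f)=\sum_W(\pi(f)W)(1)\overline{W(1)}.
\]
Here $W$ runs over a basis of the Whittaker model, orthonormal for the Kirillov inner product. Every $\Phi\in C_c^\infty(F_p^\times)$ equals $\Phi_f$ for some $f$ supported in the big cell. With the appropriate Haar measure, $B_\pi(f)=B_\pi(\Phi)$ for such $f$.

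At a finite place where $\psi$ and $\eta$ are unramified, and for $r\ge0$, define
\[
 \kappa_{p,r}(\xi)=\eta(\varpi)^jq^{-j}S(1,\xi\varpi^{2j};\varpi^j)\quad\text{if }\ord\xi=r-2j,\ j\ge0,
\]
and $\kappa_{p,r}(\xi)=0$ otherwise. The Kloosterman sum is formed with $\psi_p$.

\begin{lemma}[Kuznetsov formula]\label{lem:kuz}
Let $\Phi\in C_c^\infty(F_\infty^\times)$, let $f$ be a test function at $\fl$, and let $\mathfrak n$ be an ideal prime to $\fl$. For a constant $c_F\neq0$,
\[
 \int_{\cF_\eta}\lambda_\pi(\mathfrak n)B_{\pi_\infty}(\Phi)B_{\pi_\fl}(f)\dd\pi
 =c_F\sum_{\xi\in F^\times}\Phi(\xi)\Phi_f(\xi)\prod_{p\notin S}\kappa_{p,\ord_p\mathfrak n}(\xi).
\]
\end{lemma}

This is the adelic form of the Kuznetsov formula, obtained by integrating the automorphic kernel against $\psi$ over two copies of the unipotent group; see \cite{CPS,KL,Qi}. There is no diagonal term, because the archimedean test function is supported in the big cell. To check the factors $\kappa_{p,r}$, note that the normalized Hecke operator of index $p^r$ has
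\[
 \Phi_f(\xi)=\eta(\varpi)^jq^{-j}\sum_{xy\equiv\xi\varpi^{2j}\ (\varpi^j)}\psi\bigl((x+y)/\varpi^j\bigr)\qquad(\ord\xi=r-2j).
\]
For $j\ge1$ the terms with $\varpi\mid x$ cancel, which leaves $\kappa_{p,r}(\xi)$.

For $b\ge1$, let $\mathcal K_b$ be the principal congruence subgroup of level $\fl^b$. Let $f_b^\eta$ be the test function equal to $1$ on $\mathcal K_b$ and supported on its central translates. Directly from the definition,
\begin{equation}\label{eq:fb}
 \Phi_{f_b^\eta}(\xi)=\operatorname{vol}(\fl^b)\,|\xi|_\fl^{-1/2}\int_{|x|_\fl\ge q^b,\ \xi/x^2\in1+\fl^b}\eta(x)\psi(x+\xi/x)\dd x .
\end{equation}

\begin{lemma}\label{lem:three}
Let $\pi$ run over the $\fl$-components of $\cF_\eta$.
\begin{enumerate}
\item For fixed $f$, $B_\pi(f)$ is bounded, vanishes for large conductor, and is entire along each family $\chi_1|\cdot|^u\boxplus\chi_2|\cdot|^{-u}$.
\item We have $B_\pi(f_b^1)\ge0$. If $b$ is large in terms of $a$, then $B_\pi(f_b^1)\gg1$ for conductor exponent at most $a$.
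\item Let $\Phi=\chi(\xi)|\xi|_\fl^w\one_{\ord\xi\ge1}$, with $\chi$ of finite order and $\Re w>\theta$. Then $B_\pi(\Phi)$, summed over the shells $\ord\xi=n$, converges absolutely and uniformly in $\pi$. Every shell contributes zero once the conductor exceeds a fixed bound. Along the families in (1), $B_\pi(\Phi)$ is meromorphic in $(w,u)$.
\end{enumerate}
\end{lemma}
\begin{proof}
A $\mathcal K_b$-fixed Kirillov vector is constant on $1+\fl^b$, so evaluation at $1$ has norm $O_b(1)$ on such vectors. They exist only for bounded conductor, and Jacquet integrals are entire. This proves (1).

The operator $\pi(f_b^1)$ is a positive multiple of a projection. The Kirillov vector $\one_{\ord\xi=0}$ is a combination of at most three bounded translates of the new vector. It is therefore fixed by $\mathcal K_b$ for large $b$, which proves (2).

In (3), the shell $\ord\xi=n$ contributes $q^{-nw}$ times the coefficient of $q^{-nu}$ in
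\[
 \epsilon(1-u,\widetilde\pi\otimes\chi^{-1},\psi)\,L(u,\pi\otimes\chi)/L(1-u,\widetilde\pi\otimes\chi^{-1}).
\]
If $L(u,\pi\otimes\chi)=1$, this is a polynomial in $q^u$, and the coefficient vanishes for $n\ge1$. Otherwise the conductor of $\pi$ is bounded, because its central character is fixed, and the coefficient is $O(q^{n\theta})$. Along a family the sum is a rational function.
\end{proof}

\section{A reciprocity formula}\label{sec:rec}

\subsection{The Hecke expansion on the geometric side}

At a finite place let $I_j$ be the indicator function of $\ord\xi\in\{j,j+3,j+6,\dots\}$. Put
\[
 r_j=I_j-q^{-1}I_{j-3},\qquad
 \kl_j^\eta(\xi)=\one_{\ord\xi=-2j}\;q^{-j}\int_{|t|_p=q^j}\eta(t)\psi(t+\xi/t)\dd t,
\]
and $\kl_j=\kl_j^1$. Define $\varphi_j=\varphi_{p,j}$ by
\begin{equation}\label{eq:phij}
\begin{gathered}
 \varphi_0=I_0,\qquad\varphi_1=\kl_1-q^{-1}I_1,\qquad\varphi_2=\kl_2+r_2+q^{-1}I_{-1},\\
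 \varphi_j=\kl_j+r_j\quad(j\ge3).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:basic}
Let $\psi_p$ and $\eta_p$ be unramified, and let $\Re s$ be large. For unramified $\pi$ with central character $\eta_p$, write $L_p(s,\sym^3\pi)=\sum_rc_r(s)\lambda_\pi(p^r)$. Then
\[
 \sum_{r\ge0}c_r(s)\kappa_{p,r}(\xi)=\zeta_p(4s)|\xi|_p^{s/3}\sum_{j\ge0}\bigl(\eta(\varpi)q^{-2s/3}\bigr)^j\varphi_j(\xi).
\]
\end{lemma}
\begin{proof}
Rescale the Satake parameters by a square root of $\eta(\varpi)$ in the identity \cite[Lemma~2.3]{HS}. This gives the expansion meant in the statement:
\[
 L_p(s,\sym^3\pi)=\zeta_p(4s)\sum_{m\ge0}\ \sum_{i\ge0,\ i\ne1}\eta(\varpi)^iq^{-(m+i)s}\lambda_\pi(p^{3m+i}).
\]
For $r\ge1$ we have $\kappa_{p,r}=\one_{\ord=r}-\eta(\varpi)q^{-1}\one_{\ord=r-2}$. For $r=0$ one must add $\eta(\varpi)q^{-1}\one_{\ord=-2}+\sum_{j\ge1}\eta(\varpi)^j\kl_j$ to this expression. Put $\mathsf X=\eta(\varpi)q^{-2s/3}$. After division by $\zeta_p(4s)|\xi|_p^{s/3}$, the sum in the lemma becomes
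\[
 \sum_{i\ne1}\bigl(\mathsf X^iI_i-q^{-1}\mathsf X^{i+1}I_{i-2}\bigr)+q^{-1}\mathsf X\one_{\ord=-2}+\sum_{j\ge1}\mathsf X^j\kl_j .
\]
The coefficient of $\mathsf X^j$ is $\varphi_j$.
\end{proof}

We now fix the weight $H(\pi;s)$ at $\fl$.
\begin{itemize}
\item Over $\Q$ we use level one, and sum the Hecke operators at $3$ as in Lemma~\ref{lem:basic}. Then $H(\pi;s)$ is a positive constant times $L_3(s,\sym^3\pi)/L_3(1,\Ad\pi)$ if $\pi_3$ is unramified, and is zero otherwise. The functions $\varphi_{\fl,j}$ are given by \eqref{eq:phij}.
\item Over $K$ we fix $b\ge1$ and take $H(\pi;s)=B_{\pi_\fl}(f_b^1)$. In place of \eqref{eq:phij} we put $\varphi_{\fl,j}=\Phi_{f_b^1}\one_{\ord=-2j}$. By \eqref{eq:fb}, $\Phi_{f_b^1}=|\xi|_\fl^{s/3}\sum_jq^{-2js/3}\varphi_{\fl,j}$.
\end{itemize}
In both cases the moment to be studied is
\begin{equation}\label{eq:M}
 \cM(\Phi)=\int_{\cF_1}L^S(\tfrac12,\sym^3\pi)H(\pi;\tfrac12)B_{\pi_\infty}(\Phi)\dd\pi .
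\end{equation}

\subsection{The Airy involution}

For any place $p$ and $d\in F_p^\times$, define an operator on Schwartz--Bruhat functions by
\[
 \cA_dg(y)=\int\psi\!\left(\mu y-\frac{\mu^3}{27d}\right)\widehat g(\mu)\dd\mu .
\]
Since $\widehat{\cA_dg}(\mu)=\psi(\mu^3/27d)\widehat g(-\mu)$, it is a unitary involution.

Let $\varphi$ be a function on $F_p^\times$ such that each $\varphi^d(x)=\varphi(dx^3)$ extends to a Schwartz--Bruhat function. Define $\cA\varphi$ by $(\cA\varphi)^d=\cA_d\varphi^d$. Rescaling $x$ and $\mu$ shows that this is consistent when $d$ is changed by a cube. Thus $\cA$ is an involution, and it acts separately on each class modulo cubes. For a Schwartz function $g$ on $F_\infty$ we write $\cA g=\cA_1g$. Integration by parts gives
\begin{equation}\label{eq:comm}
 \partial\cA=-\cA\partial,\qquad y\cA=\cA D,\qquad D=-y-\frac{\partial^2}{36\pi^2}.
\end{equation}
Over $\C$ the same relations hold with $\bar y$, $\bar\partial$ and the corresponding $\overline D$.

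\subsection{Complete exponential sums}

\begin{lemma}\label{lem:stationary}
Let $\ord d=-2j$. Assume $j\ge2$ if $p\notin S$, and $j$ sufficiently large if $p=\fl$. Then
\begin{equation}\label{eq:Akl}
 \cA\kl_j^\eta(dy^3)=c_p\,q^{-j}\int_{|\mu|_p=|3|_pq^j}(\eta\omega)(-3d\mu)\psi(\mu y)\dd\mu,
\end{equation}
where $c_p\ne0$ depends only on $p$, and $c_p=1$ for $p\notin S$.
\end{lemma}
\begin{proof}
The Fourier transform of $x\mapsto\kl_j^\eta(dx^3)$ is
\[
 q^{-j}\int_{|x|_p=1}\int_{|t|_p=q^j}\eta(t)\psi(t+dx^3/t+\mu x)\dd t\dd x .
\]
The only possible critical point is $x_0=\mu^2/9d$, $t_0=-\mu^3/27d$. It lies in the domain exactly when $|\mu|_p=|3|_pq^j$. Otherwise the integral vanishes. Indeed, for $p\notin S$ the $x$-derivative of the phase then has size $\max(q^j,|\mu|_p)\ge q^2$. For $p=\fl$ the gradient in $(x,\varpi^jt)$ is $\gg q^j+|\mu|_p$, by compactness.

In the remaining case put $x=x_0X$ and $t=t_0Y$. The phase becomes
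\[
 t_0(Y+X^3/Y-3X).
\]
At $(X,Y)=(1+\alpha,1+\beta)$ the bracket is $-1+Q(\alpha,\beta)$ plus terms of degree at least three, where $Q=\beta^2-3\alpha\beta+3\alpha^2$ is the norm form of $F_p[X]/(X^2+3)$. The Gauss integral of $\psi(t_0Q)$ equals $c_p\,\omega(t_0)|t_0|_p^{-1}$. For $p\notin S$ the form is unimodular, also when $p\mid2$, and $c_p=1$.

For $p\notin S$ the critical point is unique and non-degenerate modulo $p$. The integral therefore localizes to $\alpha,\beta\in p^{\lfloor j/2\rfloor}$, where the higher terms play no role because $3\lfloor j/2\rfloor\ge j$. At $\fl$ it localizes to $\ord\alpha,\ord\beta\ge j/2-O(1)$, with the same conclusion for large $j$. Thus the Fourier transform is $c_pq^{-j}(\eta\omega)(t_0)\psi(-t_0)$. The multiplier in $\cA_d$ is $\psi(t_0)$, and $t_0$ equals $-3d\mu$ up to a square.
\end{proof}

\begin{proposition}\label{prop:local}
For $p\notin S$ and every $j\ge0$, we have $\cA\varphi_j=\omega(\varpi)^j\varphi_j$.
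\end{proposition}
\begin{proof}
The function $\varphi_j$ is supported on $\ord\xi\equiv j\pmod 3$, so we may take $\ord d=-2j$.

\medskip\noindent\emph{Case 1: $j=0$.}
Here $\varphi_0^d$ is the indicator function of the integers, on which $\psi(\mu^3/27d)=1$.

\medskip\noindent\emph{Case 2: $j\ge2$.}
Evaluating the Ramanujan sum in \eqref{eq:Akl} gives $\cA\kl_j=\omega(\varpi)^jr_j$. Since $\cA$ is an involution, also $\cA r_j=\omega(\varpi)^j\kl_j$. When $j=2$, the extra function $I_{-1}(dx^3)=\one_{\ord x\ge1}$ has Fourier transform supported on $|\mu|_p\le q$. There $\psi(\mu^3/27d)=1$, so this function is fixed.

\medskip\noindent\emph{Case 3: $j=1$.}
Write $d=d_0\varpi^{-2}$ and $\psi_0(x)=\psi(x/\varpi)$. Then $\varphi_1^d(x)=q^{-1}S(1,d_0x^3;\varpi)$ for integral $x$, and it vanishes elsewhere. We must prove that
\begin{equation}\label{eq:C}
 C(m)\psi_0\!\left(-\frac{m^3}{27d_0}\right)=\omega(\varpi)C(-m),\qquad
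 C(m)=\sum_{x\in\mathbb F_q}\sum_{t\in\mathbb F_q^\times}\psi_0\!\left(t+\frac{d_0x^3}t+mx\right).
\end{equation}
If $\omega(\varpi)=-1$, cubing permutes $\mathbb F_q$ and $C(0)=0$. So \eqref{eq:C} holds for $m=0$.

For $m\ne0$ use the substitution of Lemma~\ref{lem:stationary}, with $t_0=-m^3/27d_0$. Let $q+1-\tau(a)$ be the number of projective points of
\[
 E_a:\quad Y^2-3XY-aY=-X^3 .
\]
The curve has $q-1-\tau(a)$ affine points with $Y\ne0$. Hence $C(m)=-\sum_a\tau(a)\psi_0(t_0a)$, and \eqref{eq:C} follows from
\begin{equation}\label{eq:tau}
 \tau(-1-a)=\omega(\varpi)\tau(a).
\end{equation}

The discriminant of $E_a$ is $-27a^3(1+a)$. The curve $E_0$ has a split node, and $E_{-1}$ has a node with tangent cone $Q$. Thus $\tau(0)=1$ and $\tau(-1)=\omega(\varpi)$, as required.

Let $a\ne0,-1$. The map $(X,Y)\mapsto(Y/X,X^2/Y,-a/X)$ is birational from $E_a$ to
\[
 C_a:\quad x_1+x_2+x_3=3,\qquad x_1x_2x_3=-a .
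\]
Consider also $H_a:u^3+v^3-3uv=a$. If $\zeta$ is a primitive cube root of unity, then
\[
 (u,v)\mapsto(1+u+v,\ 1+\zeta u+\zeta^2v,\ 1+\zeta^2u+\zeta v)
\]
identifies $H_a$ with $C_{-1-a}$ over $\mathbb F_q(\zeta)$. When $\zeta\notin\mathbb F_q$, Frobenius is twisted by the exchange of $x_2$ and $x_3$. This involution has rational quotient, so it acts as $-1$ on the Jacobian. Hence $H_a$ has genus one and trace $\omega(\varpi)\tau(-1-a)$. On the other hand, $(u,v)\mapsto(uv,u^3)$ is a non-constant map $H_a\to E_a$ over $\mathbb F_q$. Isogenous curves have the same trace, and \eqref{eq:tau} follows.
\end{proof}

At $\fl$ only the shape of the dual function is needed.

\begin{lemma}\label{lem:dual3}
For $\Re s$ large, the function $|\xi|_\fl^{s/3}\sum_jq^{-2js/3}\cA\varphi_{\fl,j}$ is a finite linear combination, with coefficients holomorphic in $\Re s>0$, of fixed functions $\Phi_f$ with central character $\omega$ and of functions
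\[
 \chi(\xi)|\xi|_\fl^w\one_{\ord\xi\ge1},\qquad\chi^6=1,\quad w\in\{s/3,s\}.
\]
\end{lemma}
\begin{proof}
Each $\cA\varphi_{\fl,j}$ is locally constant and has bounded support. Near $0$ it depends only on $\xi$ modulo cubes. Any finite number of terms therefore has the stated form, and we may assume that $j$ is large. Below, $c,c',c''$ do not depend on $j$.

The critical points of $x+\xi/x$ satisfy $x^2=\xi$. So the congruence condition in \eqref{eq:fb} can be dropped for large $|\xi|_\fl$, and $\Phi_{f_b^\eta}$ is there a nonzero multiple of $\sum_j\kl_j^\eta$.

Over $K$, \eqref{eq:Akl} now gives $\cA\varphi_{\fl,j}=c\,r_{j-9}$. For large $\ord\xi$ the sum of $q^{-2js/3}r_{j-9}(\xi)$ is a combination of two finite geometric series of ratio $q^{-2s}$. It equals a function of $\ord\xi$ modulo $3$ plus a multiple of $|\xi|_\fl^{2s/3}$, as required.

Over $\Q$, \eqref{eq:Akl} is a Gauss sum for $\eta=1$ and a Ramanujan sum for $\eta=\omega$. Using $\cA^2=1$ in the second case, we get
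\[
 \cA\kl_j=c'\omega(\xi)\one_{\ord\xi=j-6},\qquad\cA r_j=c''\kl_{j+3}^\omega .
\]
The first terms contribute a multiple of $\omega(\xi)|\xi|_\fl^s$ near $0$. The second contribute a multiple of $\Phi_{f_1^\omega}$ near infinity.
\end{proof}

\subsection{Applying Poisson summation}

For $g\in C_c^\infty(F_\infty^\times)$ put
\[
 \Phi^g(\xi)=\sum_{y^3=\xi}|y|_\infty^{1/2}g(y),
\]
so that $B_\pi(\Phi^g)=|3|_\infty\Lambda_\pi(g;1/2)$.

\begin{proposition}[Reciprocity]\label{prop:rec}
There are an integer $a^*$, a bounded function $H^*$ on $\cF_\omega(a^*)$, and tempered distributions $P,P^*$ on $F_\infty$ such that, for every $g\in C_c^\infty(F_\infty^\times)$,
\[
 \cM(\Phi^g)=\int_{\cF_\omega(a^*)}L^S(\tfrac12,\sym^3\pi)H^*(\pi)\Lambda_{\pi_\infty}(\cA g;\tfrac12)\dd\pi+P(g)+P^*(\cA g).
\]
For every small $\eps>0$, each of $P,P^*$ is an integral over $|s-1/2|=\eps$ of a finite linear combination, with bounded coefficients, of evaluation at $0$ and of functionals $\Lambda_\sigma(\,\cdot\,;s)$. Here $\sigma$ is as in \eqref{eq:series}, with $\pm\nu\in\{1-s,(1-s)/3\}$.
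\end{proposition}
\begin{proof}
Let $\Re s$ be large, and put $\varphi_\infty(\xi)=\sum_{y^3=\xi}g(y)$. Apply Lemma~\ref{lem:kuz} with $\eta=1$ and $\Phi=|\xi|_\infty^{s/3}\varphi_\infty$. By Lemma~\ref{lem:basic} and the product formula,
\begin{multline}\label{eq:geom}
 \int_{\cF_1}L^S(s,\sym^3\pi)H(\pi;s)\Lambda_{\pi_\infty}(g;s)\dd\pi\\
 =c(s)\sum_{\mathfrak c}(N\mathfrak c)^{-2s/3}\sum_{\xi\in F^\times}\varphi_\infty(\xi)\prod_{p<\infty}\varphi_{p,\ord_p\mathfrak c}(\xi).
\end{multline}
Here $\mathfrak c$ runs over the nonzero integral ideals. The factor $c(s)$ is a constant times $\zeta(4s)$ over $\Q$, and a constant times $\zeta_K^S(4s)$ over $K$.

Fix $\mathfrak c=(c)$. The inner sum is supported on $\xi=dx^3$, where $dc^2$ runs over the units modulo cubes and $x\in F^\times$. For each $d$, the summand is the value at $x$ of a Schwartz--Bruhat function $\mathbf g$ on $\mathbb A_F$. Since $\psi(\mu^3/27d)=1$ for $\mu\in F$, two Poisson summations give
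\[
 \sum_{x\in F}\mathbf g(x)=\sum_{\mu\in F}\widehat{\mathbf g}(\mu)=\sum_{\mu\in F}\widehat{\cA_d\mathbf g}(\mu)=\sum_{y\in F}\cA_d\mathbf g(y).
\]
The term $x=0$ vanishes. The first and last sums are $O((N\mathfrak c)^{O(1)})$ even with absolute values inside. Indeed, they run over a fixed fractional ideal, the finite factors are polynomially bounded, and the archimedean factor decays rapidly at scale $|c|^{2/3}$. We may therefore sum over $\mathfrak c$.

The terms $y=0$ contribute $\mathcal Z(s)\cA g(0)$, where $\mathcal Z$ does not depend on $g$. The other terms give the right side of \eqref{eq:geom} with $\cA$ applied to every local factor. By Proposition~\ref{prop:local}, the factors outside $S$ are now those of Lemma~\ref{lem:basic} with $\eta=\omega$.

Apply Lemma~\ref{lem:kuz} with $\eta=\omega$, after splitting the archimedean factor dyadically and the power functions of Lemma~\ref{lem:dual3} into shells. The pieces are absolutely summable on the spectral side, by \eqref{eq:decay} and Lemma~\ref{lem:three}. Hence \eqref{eq:geom} equals
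\begin{equation}\label{eq:dual}
 \int_{\cF_\omega(a^*)}L^S(s,\sym^3\pi)H^*(\pi;s)\Lambda_{\pi_\infty}(\cA g;s)\dd\pi+\mathcal Z(s)\cA g(0).
\end{equation}
The weight $H^*(\pi;s)$ is holomorphic for $\Re s>1/3$ and bounded in $\pi$, locally uniformly in $s$.

It remains to continue to $s=1/2$. The cuspidal parts of \eqref{eq:geom} and \eqref{eq:dual} are holomorphic for $\Re s>1/3$, $s\ne1$. Each Eisenstein part is holomorphic for $\Re s>1$, and the same expression is holomorphic for $1/3<\Re s<1$. Write an Eisenstein line as $\chi_1|\cdot|^u\boxplus\chi_2|\cdot|^{-u}$, with $\Re u=0$ and $\chi_1,\chi_2$ trivial on $\R_{>0}$. Its $L$-function is
\[
 \prod_{i=0}^3L^S\bigl(s+(3-2i)u,\chi_1^{3-i}\chi_2^i\bigr).
\]
A pole requires $\chi_1^6=1$, so only finitely many lines are affected, and over $K$ they have $k=0$.

Cross $\Re s=1$ at a point near $1$ but different from it, deforming the $u$-contour. The continuation differs from the integral over $\Re u=0$ by residues at the simple poles $\pm u\in\{1-s,(1-s)/3\}$. By Lemma~\ref{lem:three}, each residue is $\Lambda_\sigma(g;s)$ or $\Lambda_\sigma(\cA g;s)$ times a meromorphic function of $s$ that does not depend on $g$.

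All terms of the identity other than $\mathcal Z(s)\cA g(0)$ have now been continued meromorphically to $1/3<\Re s<1$. So $\mathcal Z$ continues as well, unless this term vanishes for every $g$. Divide by $s-1/2$ and integrate over $|s-1/2|=\eps$. The two spectral integrals are holomorphic inside the circle, and the proposition follows.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:mean}}\label{sec:proof}

In this section $F=\Q$. Fix a small $\eps_0>0$, and let
\[
 T^{\eps_0}\le R\le T^{1-\eps_0},\qquad V=T/R,\qquad Z=TR .
\]
Let $\mathcal C$ be the class of sums of $O(1)$ functions on $y>0$ of the form
\begin{equation}\label{eq:class}
 g(y)=Z^{-1/3}\e(\pm2z)\,u(z/Z)\,b(z),\qquad z=y^{3/2}.
\end{equation}
Here $u$ lies in a bounded subset of $C_c^\infty(0,\infty)$, $\|b\|_2^2\ll Z$, and $\widehat b$ is supported where $|w|\asymp V/Z$. We call $u(z/Z)b(z)$ the amplitude. For $g\in\mathcal C$ we have $\|\cA g\|_2=\|g\|_2\ll1$, and every Schwartz seminorm of $\cA g$ is $T^{O(1)}$.

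\subsection{The dual weight}

\begin{lemma}\label{lem:support}
Let $g\in\mathcal C$. Then $P^*(\cA g)$ is negligible. Moreover, $\Lambda_\pi(\cA g;1/2)\ll T^{-A}(1+|\nu|)^{-A}$ unless $1\le|\nu|\le VT^\eps$.
\end{lemma}
\begin{proof}
Put $\vartheta=z\partial_z$ and $\kappa=\pm4\pi i$. On amplitudes, $\vartheta$ costs $V$ and $z^\alpha$ costs $Z^\alpha$. The operators in \eqref{eq:comm} act on the amplitude by
\[
 \partial:\ \tfrac32\kappa z^{1/3}\Bigl(1+\frac1{\kappa z}\vartheta\Bigr),\qquad
 D:\ \frac{z^{-1/3}}\kappa\Bigl(2\vartheta+\tfrac13+\frac1{\kappa z}\vartheta(\vartheta-\tfrac23)\Bigr).
\]
Thus $D^3$ costs $V^3/Z$, and $D\partial-3\vartheta$ costs $1+V^2/Z$. By \eqref{eq:comm}, $\Omega_s\cA=\cA\Omega_s'$, where
\[
 \Omega_s'=\tfrac19(D\partial-s)^2+4\pi^2D^3 .
\]
For bounded $s$, the operator $\Omega_s'$ costs $V^2$, and $\Omega_s'-\vartheta^2$ costs $V+V^3/Z\ll V^2T^{-\eps_0}$. Repeated use of \eqref{eq:casimir} settles the range $|\nu|>VT^\eps$.

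The remaining functionals $\Lambda$ all satisfy $\Lambda\circ\Omega_s=\lambda\Lambda$ with bounded $s$ and $\lambda$. For evaluation at $0$, take $\lambda=s^2/9$. Given \eqref{eq:class}, let $b_2''=b$, with $\widehat b_2$ having the same support as $\widehat b$. Then $\|b_2\|_2\ll(Z/V)^2\|b\|_2$. Let $g_1\in V^{-2}\mathcal C$ have amplitude $z^{-2}u(z/Z)b_2(z)$. The costs above show that
\[
 g=(\Omega_s'-\lambda)g_1+T^{-\eps_0}g_2,\qquad g_2\in\mathcal C .
\]
Hence $\Lambda(\cA g)=T^{-\eps_0}\Lambda(\cA g_2)$. Iterating, and using the polynomial bound for the seminorms at the last step, we see that $\Lambda(\cA g)$ is negligible.
\end{proof}

\begin{lemma}\label{lem:L2}
For $g\in\mathcal C$,
\[
 \int_{\pi\in\cF_\omega(a^*),\ 1\le|\nu|\le T}|\Lambda_{\pi_\infty}(\cA g;\tfrac12)|^2\dd\pi\ll T^\eps .
\]
\end{lemma}
\begin{proof}
Put $\varphi_\pm(z)=z^{1/3}\cA g(\pm z^{2/3})$ for $z>0$. Then $\int|\varphi_\pm|^2\dd z/z\ll1$ and
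\[
 \Lambda_\pi(\cA g;\tfrac12)=\frac23\sum_\pm\int_0^\infty\varphi_\pm(z)\J_\pi(\pm z^2)\frac{\dd z}z .
\]
The functions $\sqrt{2k}J_k$, for $k\ge1$ of one parity, are orthonormal in $L^2(\dd z/z)$. Bessel's inequality and \eqref{eq:weyl} therefore settle the discrete series.

For the principal series put $\Gamma_\pm(w)=\int_0^\infty\varphi_\pm(z)\e(zw)\dd z/z$. By \eqref{eq:J}, the transform is a bounded combination of four integrals
\[
 \mathcal G(t)=\int_\R G(v)e^{2itv}\dd v,\qquad G(v)=\Gamma_+(\pm2\cosh v)\ \text{ or }\ \Gamma_-(\pm2\sinh v).
\]
The functions $\Gamma_\pm$ are holomorphic in the upper half-plane, where they are $\ll T^{O(1)}(1+|w|)^{-1/3}$. By Plancherel's theorem their Dirichlet integrals are constant multiples of $\int|\varphi_\pm|^2\dd z/z$, hence bounded. Extend them to $\C$ by $\Gamma_\pm(\bar w)=\Gamma_\pm(w)$.

The Dirichlet integral is conformally invariant, and $\cosh$ and $\sinh$ are injective on the strip $0<\Im v<1$. So $G$ extends to this strip with bounded Dirichlet integral. Take Fourier transforms in $\Re v$ and use the elementary inequality
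\[
 |t||f(0)|^2\ll\int_0^1\bigl(|f'(x)|^2+t^2|f(x)|^2\bigr)\dd x\qquad(|t|\ge\tfrac12).
\]
This gives $\int_{|t|\ge1/2}|\mathcal G(t)|^2|t|\dd t\ll1$.

Since $G(v)\ll T^{O(1)}e^{-|v|/3}$, we may insert $\Psi(vT^{-\eps})$ in the integral for $\mathcal G'$. Up to a negligible error, $\mathcal G'$ is then the convolution of $\mathcal G$ with $T^{2\eps}f_0(T^\eps t)$, for a fixed Schwartz function $f_0$. Consequently
\[
 \sum_{1\le n\le T}n\sup_{n\le|t|\le n+1}|\mathcal G(t)|^2\ll\int_{1\le|t|\le T+1}\bigl(|\mathcal G|^2+|\mathcal G'|^2\bigr)|t|\dd t\ll T^{2\eps}.
\]
Now apply \eqref{eq:weyl}.
\end{proof}

\subsection{Estimate for the dual moment}

\begin{proposition}\label{prop:block}
For $g\in\mathcal C$ we have $\cM(\Phi^g)\ll V^{3/2}T^\eps$.
\end{proposition}
\begin{proof}
Apply Proposition~\ref{prop:rec}. Since $\J_\sigma(y^3)\ll1$ on the support of $g$, we have $P(g)\ll T^\eps$. By Lemmas~\ref{lem:support} and~\ref{lem:L2} and Cauchy's inequality, the rest is
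\[
 \ll T^\eps\left(\int_{\pi\in\cF_\omega(a^*),\ |\nu|\le VT^\eps}|L^S(\tfrac12,\sym^3\pi)|^2\dd\pi\right)^{1/2}+1 .
\]
The cuspidal part of the integral is $O(V^3T^\eps)$ by Corollary~\ref{cor:second}. The Eisenstein part satisfies the same bound by Lemma~\ref{lem:L}(2).
\end{proof}

\subsection{General spectral weights}

\begin{proposition}\label{prop:general}
Let $\Theta$ be smooth and supported in $[T/2,3T]$, with $\Theta^{(j)}\ll_jT^{1-\delta j}$ for all $j\ge0$. Then
\begin{multline*}
 \sum_\phi\cL_\phi\Theta(t_\phi)-\frac13\int\Theta(t)\,t\dd t\\
 \ll T^\eps\Bigl(T^2\|\Theta'\|_2^{1/2}\|\Theta''\|_2^{1/2}+T^{1/2}\|\Theta\|_1+T\|\Theta\|_\infty\Bigr)+1 .
\end{multline*}
\end{proposition}
\begin{proof}
Take $\eps_0<\delta/2$ and $M_1=T^{1-\eps_0}$. Write $\Theta(t)=\int\Xi(v)e^{2itv}\dd v$, and insert the partition
\[
 1=\Psi(M_1v)+\sum_{R=M_1/2,\,M_1/4,\,\dots}\bigl(\Psi(Rv)-\Psi(2Rv)\bigr).
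\]
For $|v|\gg T^{-\eps_0}$, the function $\Xi$ and its derivatives are $O(T^{-A}(1+|v|)^{-A})$. We may therefore discard the terms $R<T^{\eps_0}$.

The first term of the partition gives the weight
\[
 \int\Theta(T')\frac1{M_1}h_0\!\left(\frac{t-T'}{M_1}\right)\dd T',\qquad h_0(x)=\frac1\pi\int\Psi(v)e^{2ixv}\dd v .
\]
The function $h_0$ has integral $1$ and is admissible in \eqref{eq:HS}. So this term contributes
\[
 \frac13\int\Theta(t)\,t\dd t+O\bigl(T^{1/2+3\eps_0}\|\Theta\|_1\bigr).
\]

Let $\Xi_R$ be one of the remaining pieces of $\Xi$, and let $\Theta_R$ be the corresponding piece of $\Theta$. We have $\Theta_R\ll\|\Theta\|_\infty$, and $\Theta_R(t)\ll(T+|t|)^{-A}$ outside $[T/4,4T]$. We may thus replace $\Theta_R(t)$ by
\[
 \Theta_R(t)+\Theta_R(-t)=\int G(v)e^{2itv}\dd v,\qquad G(v)=\Xi_R(v)+\Xi_R(-v).
\]
By Plancherel's theorem,
\begin{equation}\label{eq:G2}
 \|G\|_2\ll\min\bigl(R\|\Theta'\|_2,R^2\|\Theta''\|_2\bigr)\le R^{3/2}\|\Theta'\|_2^{1/2}\|\Theta''\|_2^{1/2}.
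\end{equation}

Write $G(v)=\Gamma(2\cosh v-2)$, with $\Gamma$ supported on positive $w\asymp R^{-2}=V/Z$, and define $\Phi$ by \eqref{eq:PhiGamma}. By \eqref{eq:inversion}, the sum over $\phi$ is a constant multiple of the Maass cuspidal part of $\cM(\Phi)$. Holomorphic forms of level one contribute nothing to $\cM(\Phi)$, since their symmetric cubes have root number $-1$ \cite[\S5.1]{HS}. The Eisenstein part is, up to a negligible error,
\[
 \ll\|\Theta\|_\infty\int_{T/4}^{4T}\frac{|\zeta(\frac12+it)\zeta(\frac12+3it)|^2}{|\zeta(1+2it)|^2}\dd t\ll T^{1+\eps}\|\Theta\|_\infty,
\]
by the fourth moment of the zeta function.

It remains to bound $\cM(\Phi)$. We have
\[
 \widehat\Gamma(z)=\int_0^\infty G(v)\,\e\bigl(z(2\cosh v-2)\bigr)\,2\sinh v\dd v .
\]
Here $G$ is a cutoff to $v\asymp1/R$ times a superposition of $e^{\pm2iT'v}$ with $T'\asymp T$. Unless $|z|\asymp Z$, the phase has derivative $\gg V+|z|/R^2$ in the variable $Rv$. In that case $\widehat\Gamma$ and its derivatives are $O((T+|z|)^{-A})$, because $V\ge T^{\eps_0}$. By \eqref{eq:decay} we may insert a smooth cutoff to $|z|\asymp Z$ in \eqref{eq:PhiGamma}.

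Since $\|\widehat\Gamma\|_2\ll R^{-1/2}\|G\|_2$ and $Z/R=T$, the resulting function is $T^{1/2}\|G\|_2\,\Phi^g$ with $g\in\mathcal C$. Proposition~\ref{prop:block} and \eqref{eq:G2} bound its contribution by
\[
 T^{1/2+\eps}V^{3/2}\|G\|_2\ll T^{2+\eps}\|\Theta'\|_2^{1/2}\|\Theta''\|_2^{1/2}.
\]
There are $O(\log T)$ values of $R$, and $\eps_0$ is arbitrarily small.
\end{proof}

\subsection{Completion of the proof}

Fix a smooth function $u$, supported in $[1/2,3]$ and equal to $1$ on $[2/3,5/2]$. As $M$ is smaller than the height by a fixed power, inserting $u$ below causes only negligible errors.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\Theta(t)=u(t/T)h((t-T)/M)$ in Proposition~\ref{prop:general}. Then $\|\Theta^{(j)}\|_2\ll M^{1/2-j}$, $\|\Theta\|_1\ll M$ and $\|\Theta\|_\infty\ll1$. Since $h$ is even, the main term is $\frac13TM\int h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mean}]
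Let $\alpha\in L^2[X,2X]$ have norm $1$, and take
\[
 \Theta(t)=u(t/X)\int_X^{2X}\alpha(T)h\!\left(\frac{t-T}M\right)\dd T .
\]
Young's inequality gives $\|\Theta^{(j)}\|_2\ll M^{1-j}$, $\|\Theta\|_1\ll MX^{1/2}$ and $\|\Theta^{(j)}\|_\infty\ll M^{1/2-j}$. By Proposition~\ref{prop:general},
\[
 \int_X^{2X}\alpha(T)E_h(T,M)\dd T\ll X^\eps\bigl(X^2M^{-1/2}+XM\bigr).
\]
The supremum over $\alpha$ gives the mean square bound. The last assertion follows from Chebyshev's inequality.
\end{proof}

\section{Applications}\label{sec:app}

\begin{proof}[Proof of Corollary~\ref{cor:sharp}]
Choose a smooth majorant and a smooth minorant of $\one_{(T,2T]}$, each with transitions of length $M=T^{1/2}$. For both, $\|\Theta'\|_2\|\Theta''\|_2\ll M^{-2}$. Proposition~\ref{prop:general} and positivity give
\[
 \sum_{T<t_\phi\le2T}\cL_\phi=\frac{T^2}2+O\bigl(TM+T^{2+\eps}/M+T^{3/2+\eps}\bigr).
\]
Now sum over dyadic intervals.
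\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:app}]
We follow \cite[\S4]{HS}. By Corollary~\ref{cor:sharp} and the bounds for $L(1,\sym^2\phi)$, the sum of $L(1/2,\sym^3\phi)$ over the window is $T^{1+o(1)}M$. This gives the bound for large values. The non-vanishing statement follows from H\"older's inequality and the estimate
\[
 \sum_{T\le t_\phi\le2T}L(\tfrac12,\sym^3\phi)^{10}\ll T^{10+\eps}
\]
of \cite[Theorem~1.4]{HL}. Finally, as recalled in \cite[\S4.3]{HS}, Watson's formula gives
\[
 |\langle1,\phi^3\rangle|\ll T^{-1+\eps}L(\tfrac12,\sym^3\phi)^{1/2}L(\tfrac12,\phi),
\]
and the spectral large sieve bounds the sum of $L(1/2,\phi)^2$ over the window by $T^{1+\eps}M$. Cauchy's inequality finishes the proof.
\end{proof}

\section{The Eisenstein field}\label{sec:K}

In this section $F=K$, so $\omega=1$. For $1\le W\le U$, let $N_a(U,W)$ be the integral of $L^S(1/2,\sym^3\pi)\dd\pi$ over
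\[
 \{\pi\in\cF_1(a):\ |t|,|k|\le U,\ \min(|t|,|k|)\le W\}.
\]
The integrand is nonnegative by Lemma~\ref{lem:L}. For $\beta>0$ consider the statement
\begin{equation}\label{eq:hyp}
 N_a(U,W)\ll_aU^{3+\beta}W\quad\text{for every $a$ and all }1\le W\le U.
\end{equation}
It holds for $\beta=9/2$, by \eqref{eq:weyl} and Lemma~\ref{lem:L}. We assume it for some $\beta$ and prove it for $\beta/2$.

\subsection{Functions concentrated near a line}

Write $y=y_1+iy_2$, with partial derivatives $\partial_1,\partial_2$. Let $X>0$ and $V\ge1$. A function is \emph{of type $(X,V)$} if it equals $f_0(y_1/X,Vy_2/X)$, with $f_0$ in a bounded subset of the Schwartz space. Its axis is the real line. By rotation we define the type along any line through $0$. We use three rules for a function $f$ of type $(X,V)$.
\begin{enumerate}
\item[(a)] The transform $\widehat f$ is $X^2/V$ times a function of type $(V/X,V)$ along $i\R$.
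\item[(b)] Multiply $f$ by a smooth dyadic cutoff to $|y|\asymp X'$. If $X'\le X$, the result is of type $(X',\max(1,VX'/X))$. If $X'\ge X$, it is $(X/X')^N$ times a function of type $(X',V)$.
\item[(c)] Let $f$ be supported in $|y|\asymp X$. Let $y\mapsto y'$ be a change of variable on its support, with $|y'|\asymp X'$, such that the rescaled map and its inverse have bounded derivatives. If it takes the axis into a line through $0$, then $f$ is of type $(X',V)$ along that line, as a function of $y'$.
\end{enumerate}
Rules (a) and (b) follow by scaling. For (c), rescale to $X=X'=1$. Near the axis, differentiation along the new line is a combination of $\partial_1$ and $y_2\partial_2$ with smooth coefficients, and both cost $1$. Away from the axis, $f$ and its derivatives are $O(V^{-N})$.

\subsection{The two integral transforms}

Let $Y\ge1$ and $1\le V\le Y^{3/2}$, and put $Y^*=VY^{-1/2}$. Let $f$ be of type $(Y,V)$, supported where $|y|\asymp Y$ and $y_1\le0$. For either branch of the square root, put
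\begin{equation}\label{eq:gK}
 g(y)=Y^{-1}\psi(2y^{3/2})f(y).
\end{equation}

\begin{lemma}\label{lem:airyK}
The function $Y^*\cA g$ is of type $(Y^*,V)$.
\end{lemma}
\begin{proof}
Write $y^{1/2}=\rho=\rho_1+i\rho_2$. On the support, $|\rho_2|\asymp Y^{1/2}$ and $\rho_1=y_2/2\rho_2$. So on $f$ the operators $\partial_1,\partial_2,\rho_1,\rho_2$ cost $1/Y$, $V/Y$, $Y^{1/2}/V$, $Y^{1/2}$ respectively. Applying $\partial_1,\partial_2,D$ to $g$ amounts to applying
\[
 \partial_1+12\pi i\rho_1,\qquad\partial_2-12\pi i\rho_2,\qquad
 -\frac1{36\pi^2}\Bigl(\partial^2+12\pi i\rho\partial+\frac{3\pi i}\rho\Bigr)
\]
to $f$. For $\overline D$, replace $\partial,\rho$ by $\bar\partial,\bar\rho$ in the last expression. Since $V\le Y^{3/2}$, the first two operators cost $1/Y^*$ and $V/Y^*$, while $D$ and $\overline D$ cost $Y^*$. Moreover,
\[
 \partial^2-\bar\partial^2=-i\partial_1\partial_2,\qquad\rho\partial-\bar\rho\bar\partial=i(\rho_2\partial_1-\rho_1\partial_2).
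\]
Hence $D-\overline D$ costs only $V/Y^2+Y^{-1/2}\ll Y^*/V$.

Every function \eqref{eq:gK} has $L^2$-norm $O(V^{-1/2})$. By \eqref{eq:comm} and unitarity, the same bound holds for any word in
\[
 y_1/Y^*,\qquad Vy_2/Y^*,\qquad Y^*\partial_1,\qquad Y^*\partial_2/V
\]
applied to $\cA g$. Rescale and apply Sobolev's inequality.
\end{proof}

\begin{lemma}\label{lem:besselK}
For $|\nu|\ge1$,
\[
 \Lambda_\pi(\cA g;\tfrac12)\ll\frac{(\log2V)^2}{V|\nu|}\left(1+\frac{|\nu|+|tk|}V\right)^{-N}.
\]
\end{lemma}
\begin{proof}
We prove this with $\cA g$ replaced by $f^*/Y^*$, for any $f^*$ of type $(Y^*,V)$. Note that $t$ is real and $(Y^*)^3\le V^2$. On this type, $y\partial+\bar y\bar\partial$ costs $1$, $y\partial-\bar y\bar\partial$ costs $V$, and $y^3-\bar y^3$ costs $(Y^*)^3/V$. Hence $\Omega_{1/2}$ costs $V^2$ and $\Omega_{1/2}-\overline\Omega_{1/2}$ costs $V$. Their eigenvalues in \eqref{eq:casimir} are $\nu^2$ and $2itk$. It therefore suffices to treat $N=0$.

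Split $|y|f^*(y)/Y^*$ smoothly into pieces on $|y|\asymp X$, each supported in a sector that meets at most one real half-axis. Put $z=y^{3/2}$ and $Z'=X^{3/2}$. By (b) and (c), a piece is $\alpha_Xf_X(z)$, with $f_X$ of type $(Z',V')$ along $\R$ or $i\R$. Here
\[
 (\alpha_X,V')=\begin{cases}\bigl(X/Y^*,\ \max(1,VX/Y^*)\bigr),&X\le Y^*,\\ \bigl((Y^*/X)^N,\ V\bigr),&X>Y^*.\end{cases}
\]
By \eqref{eq:J}, the piece contributes a constant times
\[
 \alpha_X\int_{\C/2\pi i\Z}\Gamma(2\cosh v)\,e^{4itv_1+2ikv_2}\dd v,
\]
where $\Gamma$ is the Fourier transform of $f_X(z)|z|^{-2}$. By (a), $\nabla\Gamma\ll Z'/V'$, with rapid decay outside a rectangle with sides $V'/Z'$ and $1/Z'$.

Integrate by parts once in $v$, and then substitute $w=2\cosh v$. The integral is
\[
 \ll\frac1{|\nu|}\int_\C\frac{|\nabla\Gamma(w)|}{|w^2-4|^{1/2}}\dd w
 \le\frac1{|\nu|}\sum_\pm\int_\C\frac{|\nabla\Gamma(w)|}{|w\pm2|}\dd w\ll\frac{\log2V'}{V'|\nu|}.
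\]
In the last step we used that the integral of $1/|w-w_0|$ over any such rectangle is $O((\log2V')/Z')$. Finally, $\sum_X\alpha_X/V'\ll(\log2V)/V$.
\end{proof}

\subsection{Estimate for the dual moment}

\begin{proposition}\label{prop:blockK}
Under \eqref{eq:hyp}, the function \eqref{eq:gK} satisfies
\[
 \cM(\Phi^g)\ll Y^\eps\bigl(V^{1+\beta}+Y^{3/2}/V\bigr).
\]
\end{proposition}
\begin{proof}
Apply Proposition~\ref{prop:rec}. Split the range $|\nu|\ge1$ into dyadic parts $|\nu|\asymp U$ and $1+\min(|t|,|k|)\asymp W$. On such a part $|\nu|+|tk|\gg UW$. By Lemma~\ref{lem:besselK} and \eqref{eq:hyp} with $a=a^*$, this range contributes
\[
 \ll Y^\eps\sum_{U,W}\frac{U^{2+\beta}W}V\left(1+\frac{UW}V\right)^{-N}\ll Y^\eps V^{1+\beta}.
\]

Write $\cA g=f^*/Y^*$, as in Lemma~\ref{lem:airyK}, and put $\Delta=Y^*/V=Y^{-1/2}$. The derivatives of $f^*$ of order $j$ are $O(\Delta^{-j})$. Consider a functional $\Lambda_\sigma(\,\cdot\,;s)$ in $P^*$. By \eqref{eq:series}, on $|y|\le1$ it is a sum of two regularized powers $|y|^{2s-2\pm6\nu}$ times smooth functions. The exponents have real part at least $-4-8\eps$. Use homogeneity on $|y|\ll\Delta$, and absolute values on $\Delta\ll|y|\le1$ and on $|y|\ge1$. This gives
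\[
 \Lambda_\sigma(\cA g;s)\ll\frac{\Delta^{-2-8\eps}+\|f^*\|_1}{Y^*}\ll\frac{Y^{3/2+4\eps}}V+\Delta .
\]
For $|\nu|<1$, the kernel of $\Lambda_\pi(\,\cdot\,;1/2)$ is $O(|y|^{-1}+|y|^{-5/3})$ by \eqref{eq:ode}, so the same bound holds. Finally, $\cA g(0)\ll Y^{1/2}/V$ and $P(g)\ll Y^\eps$. All these terms are acceptable, since $Y^{3/2}/V\ge1$.
\end{proof}

For an even function $G$ supported in $|v|\le1/2$, let $\cM[G]$ denote \eqref{eq:M} with $\check G(\pi_\infty)$ in place of $B_{\pi_\infty}(\Phi)$. By \eqref{eq:chi},
\[
 \check G(\pi_\infty)=\int G(v)e^{4itv_1+2ikv_2}\dd v .
\]

\begin{lemma}\label{lem:piece}
Assume \eqref{eq:hyp}, and let $R,V\ge1$. If $G$ is of type $(R^{-2},V)$ as a function of $w=2\cosh v-2$, then
\[
 \cM[G]\ll(RV)^\eps\bigl(V^{2+\beta}+VR^2\bigr).
\]
\end{lemma}
\begin{proof}
Use \eqref{eq:PhiGamma} and \eqref{eq:inversion}. By (a), $\widehat\Gamma$ is $R^{-4}V^{-1}$ times a function of type $(VR^2,V)$ along $i\R$. The part of $\Phi$ with $|z|\ll1$ contributes $O(1)$, by \eqref{eq:decay}.

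Consider a dyadic part $|z|\asymp Z$ with $1\le Z\le VR^2$, and put $V_Z=\max(1,Z/R^2)\le Z$. Choose a smooth function of $\arg y$, supported in $y_1\le0$, whose three rotations by cube roots of unity sum to $1$. On this half-plane, $y^{3/2}$ is imaginary only on the negative real axis. By (b) and (c), this part of $\Phi$ is therefore $Z^2R^{-4}V^{-1}$ times a sum of two functions $\Phi^g$. Each $g$ is as in \eqref{eq:gK}, with parameters $(Z^{2/3},V_Z)$. By Proposition~\ref{prop:blockK}, the contribution is
\[
 \ll Z^{2+\eps}R^{-4}V^{-1}\bigl(V^{1+\beta}+R^2\bigr).
\]
For $Z>VR^2$ the same argument applies with $V_Z=V$, and gains $(VR^2/Z)^N$. Summing over $Z$ proves the lemma.
\end{proof}

\subsection{Iteration and completion}

Given $a$, choose $b$ as in Lemma~\ref{lem:three}(2). Then $H\ge0$ everywhere, and $H\gg1$ on $\cF_1(a)$. We may assume that $U$ and $W$ are powers of $2$, and we let $R$ run over powers of $2$.

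\begin{lemma}\label{lem:full}
For every $a$ we have $N_a(U,U)\ll U^{4+\eps}$.
\end{lemma}
\begin{proof}
Let $G_0\neq0$ be smooth, radial and nonnegative, supported in $|v|\le1/10$, with nonnegative Fourier transform. The transform of $G_0(Uv)$ is nonnegative on all $\pi_\infty$, including the complementary series. It is $\gg U^{-2}$ for $|t|,|k|\le U$. So it suffices to show that $\cM[G_0(Uv)]\ll U^{2+\eps}$. Write
\[
 G_0(v)=(c_0+c_1|v|^2+c_2|v|^4)\Psi(v)+G_1(v),
\]
where $G_1$ vanishes to order $6$ at $0$.

Since $v^2$ is a holomorphic function of $w$, both $\Psi(Uv)$ and $|Uv|^4\Psi(Uv)$ are of type $(U^{-2},1)$ in $w$. They contribute $O(U^{2+\eps})$ by Lemma~\ref{lem:piece}.

The function $|v|^2$ is not smooth in $w$, so we write
\[
 |v|^2\Psi(Uv)=|v|^2\Psi(v)-\sum_{1\le R<U}|v|^2\bigl(\Psi(Rv)-\Psi(2Rv)\bigr).
\]
The first term is a fixed smooth function of $v$ and contributes $O(1)$. The term $R$ is $R^{-2}$ times a function of type $(R^{-2},1)$ in $w$, and contributes $O(R^\eps)$. After multiplication by $U^2$, the total is $O(U^{2+\eps})$.

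Finally, split $G_1(Uv)$ into pieces on $|v|\asymp1/R$ with $R\gg U$. Each is $(U/R)^6$ times a function of type $(R^{-2},1)$ in $w$, and contributes $O((U/R)^6R^{2+\eps})$. These bounds sum to $O(U^{2+\eps})$. Termwise summation is justified by \eqref{eq:hyp} with $\beta=9/2$, since the transform of a piece is $O((U/R)^6R^{-2}(1+|\nu|/R)^{-N})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:K}]
Let $u\ne0$ be smooth, even and nonnegative, supported in $[-1/10,1/10]$, with nonnegative Fourier transform. Put
\[
 G(v)=UW\bigl(u(Uv_1)u(Wv_2)+u(Wv_1)u(Uv_2)\bigr).
\]
Then $\check G\ge0$ everywhere, and $\check G\gg1$ on the region defining $N_a(U,W)$. Hence $N_a(U,W)\ll\cM[G]$. Decompose
\[
 G=G\,\Psi(Uv)+\sum_{W\le R<U}G\,\bigl(\Psi(Rv)-\Psi(2Rv)\bigr).
\]
The transform of the first term is $O((W/U)(1+|\nu|/U)^{-N})$. By Lemma~\ref{lem:full}, it contributes $O(U^{3+\eps}W)$.

The map $v\mapsto2\cosh v-2$ takes both coordinate axes into $\R$. Apply (c) on sectors. It shows that the term $R$ is $UW$ times a function of type $(R^{-2},U/R)$ in $w$. By Lemma~\ref{lem:piece},
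\begin{align*}
 N_a(U,W)&\ll U^{3+\eps}W+U^{1+\eps}W\sum_{W\le R<U}\bigl((U/R)^{2+\beta}+UR\bigr)\\
 &\ll U^{3+\eps}W+U^{3+\beta+\eps}W^{-1-\beta}.
\end{align*}
The first term dominates when $W\ge U^{\beta/(2+\beta)}$. Since $N_a(U,W)$ is nondecreasing in $W$, we obtain for all $1\le W\le U$
\[
 N_a(U,W)\ll U^{3+\eps}\max\bigl(W,U^{\beta/(2+\beta)}\bigr)\ll U^{3+\beta/2}W,
\]
if $\eps$ is small in terms of $\beta$. As $a$ was arbitrary, \eqref{eq:hyp} holds with $\beta/2$.

Finitely many iterations give \eqref{eq:hyp} for any prescribed $\beta>0$. Removing the harmonic weight and restoring the Euler factor at $\fl$ costs $O(U^\eps)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:second}]
There are $O(V)$ representations $\pi$ in the sum that are induced from Hecke characters of $K$. They contribute $O(V^{3+\eps})$, by Lemma~\ref{lem:L}(2).

Every other $\pi$ has a cuspidal base change $\Pi$ to $K$, and the map $\pi\mapsto\Pi$ is at most two-to-one \cite{La}. The representation $\Pi$ has trivial central character, is unramified outside $\fl$, and has bounded conductor. Its parameters are $(t,0)$ if $\pi_\infty$ is a principal series with parameter $t$, and $(0,k)$ if $\pi$ has weight $k+1$. Since $\pi\otimes\chi_{-3}$ is the complex conjugate of $\pi$, and $\chi_{-3}^3=\chi_{-3}$,
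\[
 L^S(\tfrac12,\sym^3\Pi)=L^S(\tfrac12,\sym^3\pi)\,L^S(\tfrac12,\sym^3\pi\otimes\chi_{-3})=|L^S(\tfrac12,\sym^3\pi)|^2 .
\]
The corollary follows from positivity and Theorem~\ref{thm:K} with $U=V$ and $W=1$.
\end{proof}

\end{document}
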